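\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\Bor}{\mathcal{B}}

\begin{document}

\title[A Uniform Inertia Theorem]{A Uniform Inertia Theorem for Finite and Profinite Covers of the Affine Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Galois Cover, Inertia Conjecture, Conductor, Profinite Group}

\begin{abstract}
Let $p>13$. It is shown that a finite group generated by $r$ conjugates of an element $\tau$ of order $p$ is the Galois group of an \'etale cover of the affine line in characteristic $p$ with inertia group $\langle\tau\rangle$ and with conductor bounded in terms of $p$ and $r$ alone. This characterizes the profinite groups which occur with inertia of order $p$. For products of non-abelian simple groups the minimal conductor is determined up to a factor depending only on $p$.
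\end{abstract}

\maketitle

\section{Introduction}
Fix an algebraically closed field $k$ of characteristic $p>0$. By the work of Serre \cite{Se} and Raynaud \cite{R94} on Abhyankar's conjecture, the finite quotients of $\pi_1(\A^1_k)$ are the quasi $p$-groups, that is, the groups generated by their $p$-elements. Call $(G,P)$ \emph{realizable} if some connected $G$-Galois \'etale cover of $\A^1_k$ has $P$ as an inertia group above $\infty$. The wild part of Abhyankar's inertia conjecture (\cite[Section 16]{Ab}, \cite[Conjecture 4.2]{HOPS}) reads as follows.

\begin{conj}\label{conj}
If $P$ is a $p$-subgroup of a finite group $G$ whose conjugates generate $G$, then $(G,P)$ is realizable.
\end{conj}

Raynaud's theorem gives this for Sylow subgroups. A realizable $P$ can always be enlarged (\cite[Theorem 2]{Ha}), so the difficulty lies with small $P$. Das and Kumar \cite{DK} treated subgroups of $A_d$ containing a $p$-cycle and certain products of Alternating groups, and Das \cite{Da} extended this to all products of simple Alternating groups for odd $p$. See \cite{BP}, \cite{MP}, \cite{ObPSL} and \cite{HOPS} for other cases.

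A second problem is to find how little ramification is needed. If $P=\langle\tau\rangle$ has order $p$, the ramification filtration has a single jump $h$, the \emph{conductor}, and the genus $g$ of the cover is given by
\[2g-2=|G|\big((h+1)(1-1/p)-2\big).\]
Covers with small or minimal ramification have been found for Alternating groups (\cite{MP}, \cite{DK}), for some groups with Sylow subgroups of order $p$ (\cite{Pr}) and for some metabelian groups (\cite{Gr}, \cite{KM}).

Let $h(G,\tau)$ be the least conductor with which $(G,\langle\tau\rangle)$ is realized, and let $r(G,\tau)$ be the least number of conjugates of $\tau$ which generate $G$. Then $r(G,\tau)\le h(G,\tau)$ (Lemma \ref{lower}). Over $\mathbb{C}$, Riemann's existence theorem turns $r$ generating conjugates into a cover with $2r$ branch points, however large $G$ is. Our main result is an analogue for a single wild branch point.

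\begin{theorem}[Theorem \ref{main}]\label{A}
Let $p>13$ and $r\ge1$. There is a number $H(p,r)$ with the following property. If a finite group $G$ is generated by $r$ conjugates of an element $\tau$ of order $p$, then $(G,\langle\tau\rangle)$ is realizable with conductor at most $H(p,r)$.
\end{theorem}

In particular the genus can be taken linear in $|G|$. Because the bound does not depend on $G$, it passes to infinite covers.

\begin{corollary}[Corollary \ref{profinite}]
Let $p>13$ and let $k$ have infinite transcendence degree over $\F_p$. Let $G$ be a profinite group and let $\tau\in G$ have order $p$. Then $G$ is the Galois group of an extension of $k(x)$, unramified over $\A^1$ and with inertia group $\langle\tau\rangle$ above $\infty$, if and only if finitely many conjugates of $\tau$ generate $G$ topologically.
\end{corollary}

This applies to the profinite completion of any finitely generated residually finite group which is normally generated by an element of order $p$, for example to $SL_n(\widehat{\Z})$ with $n\ge p$. For products of simple groups we obtain the correct order of magnitude.

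\begin{theorem}[Corollary \ref{sharp}]
Let $p>13$. There is a constant $C(p)$ such that
\[r(G,\tau)\le h(G,\tau)\le C(p)\,r(G,\tau)\]
whenever $G$ is a finite product of non-abelian finite simple groups, normally generated by an element $\tau$ of order $p$. If $G$ is simple, $h(G,\tau)$ equals $\log|G|/\log|\tau^G|$ up to a factor bounded in terms of $p$.
\end{theorem}

Forgetting the bounds, we get Conjecture \ref{conj} for $p>13$ whenever $|P|=p$ or $G$ is simple. We do not treat $p\le 13$, general $P$, or the tame part of the conjecture. The proofs use the classification of finite simple groups, and the constants are not explicit.

We argue as follows. Boundedly many covers with the same inertia group can be patched at bounded cost. So the task is to generate $G$ by boundedly many realizable subgroups through the \emph{same} element $\tau$. For simple groups we construct such subgroups and move them by the centralizer of $\tau$. A general group has too many chief factors to allow a new cover for each. Instead a fixed number of covers is lifted through the entire chief series, and at each step the lifts are chosen so that they continue to generate. A theorem of Nikolov and Segal \cite{NS} ensures that there are enough lifts.

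The patching follows Raynaud \cite{R94}, Harbater \cite{Ha} and Pries \cite{Pr}. The use of quadratic maps on quasi-minimal normal subgroups is adapted from Segal \cite{Sg}. The counting of lifts goes back to Gasch\"utz, and our projective pairs are a relative form of universal Frattini covers (see \cite{FJ} for both). Section \ref{sec_cyclic} uses Raynaud's reduction method, and a pullback in the spirit of \cite{Ku}.

Section \ref{sec_prelim} fixes notation and lists the quoted group theory. Sections \ref{sec_patch} and \ref{sec_lift} contain the patching and lifting results. Section \ref{sec_cyclic} concerns groups with cyclic Sylow subgroups. Simple groups and their products are treated in Section \ref{sec_simple}, and arbitrary groups in Section \ref{sec_general}.

\section{Preliminaries}\label{sec_prelim}
From now on $p>13$, $P=\Z/p$, and $\ell$ denotes a prime different from $p$. A quantity is \emph{bounded} if it is bounded in terms of $p$ and of the parameters fixed in the statement at hand.

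\subsection{Group theory}
A \emph{pair} is a profinite group with a distinguished element $\tau$ satisfying $\tau^p=1$. Morphisms of pairs preserve $\tau$, and a \emph{subpair} is a closed subgroup containing $\tau$. We regard $P$ as a pair generated by $\tau$. Let $r(G)\in\{1,2,\dots,\infty\}$ be the least number of conjugates of $\tau$ which generate $G$ topologically. One of them can be taken to be $\tau$. If $r(G)\le r$, then $\dim[V,\tau]\ge\dim V/r$ for every nontrivial irreducible module $V$, and $\tau$ moves at least $1/r$ of the points of every nontrivial transitive $G$-set.

A surjection $E\to B$ of pairs is \emph{minimal} if no proper subpair of $E$ maps onto $B$. In that case, if $\tau,\tau^{g_2},\dots,\tau^{g_r}$ generate $B$, then any lifts of the $g_i$ give generators of $E$.

\begin{lemma}\label{frattini}
The kernel $N$ of a minimal surjection $E\to B$ of finite pairs is solvable.
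\end{lemma}
\begin{proof}
The element $\tau$ normalizes a Sylow $p$-subgroup $S$ of $N$. By the Frattini argument $N_E(S)$ maps onto $B$, so $S$ is normal. The number of Sylow $\ell$-subgroups of $N/S$ is prime to $p$. So $\tau$ normalizes one of them, and it is normal for the same reason.
\end{proof}

Let $B$ be a finite pair with $r(B)<\infty$. Its abelianization has order at most $p$, so it has a universal central extension $B^*$ with kernel of order prime to $p$. This is again a pair, $r(B^*)=r(B)$, and $H^2(B^*,\Z/\ell)=0$ for all $\ell\ne p$.

For a finite group $G$, let $G_0$ be the intersection of the centralizers of its non-abelian simple chief factors. Then $G/G_0$ is an extension of a solvable group of derived length at most $3$ by a product of non-abelian simple groups (\cite[Section 1.1]{NS}). The \emph{rank} of a group of Lie type is that of the corresponding simple algebraic group. We use the following known results.

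\begin{theorem}\label{quoted}
Let $T$ be a non-abelian finite simple group and $G$ a finite group.
\begin{enumerate}
\item \textup{(\cite{LS})} If $S$ is a normal subset of $T$ with $|S|\ge2$, then $S^m=T$ for some $m=O(\log|T|/\log|S|)$. Every element of $T$ is a product of $O(1)$ involutions.
\item \textup{(\cite{PS}, \cite{BGT})} If $T$ is of Lie type and $S$ generates $T$, then $S^3=T$ or $|S^3|\ge|S|^{1+\epsilon}$, where $\epsilon>0$ depends only on the rank.
\item \textup{(\cite{GPSS})} If $T$ is of Lie type and $S\subseteq T$ with $|S|\ge2$, then $T$ is a product of at most $c\log|T|/\log|S|$ conjugates of $S$, where $c$ depends only on the rank.
\item \textup{(\cite{LPS})} $G$ has $O(n^{3/2})$ core-free maximal subgroups of index $n$.
\item \textup{(\cite[Theorem 1.1]{NS})} If $G$ has $d$ generators and $G=G_0\langle y_1,\dots,y_d\rangle=[G,G]\langle y_1,\dots,y_d\rangle$, then $G$ is generated by a number of conjugates of the $y_i$ which is bounded in terms of $d$.
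\item \textup{(\cite[Theorem 7.6.1]{GLS})} If a Sylow $p$-subgroup $S$ of $T$ is not cyclic and a proper subgroup contains $N_T(Q)$ for all $1\ne Q\le S$, then $T$ is $PSL_2(p^a)$, $PSU_3(p^a)$ or $A_{2p}$.
\item \textup{(\cite{Be})} A proper subgroup of $PSL_p(q)$ or $PSU_p(q)$ which contains a Singer subgroup normalizes it, and so is solvable.
\end{enumerate}
The implied constants are absolute. Parts (6) and (7) use $p>13$.
\end{theorem}

For standard facts on groups of Lie type we refer to \cite{GLS} and \cite{SS}. In particular, an automorphism of order $p$ is inner-diagonal or is conjugate to a standard field automorphism (\cite[Proposition 4.9.1]{GLS}).

\subsection{Ramification}
Let $K$ be algebraically closed of characteristic $p$, let $\pi=\pi_1(\A^1_K)$, and let $I$ be an inertia group at $\infty$. For $f\in K[x]$ let $\chi_f\colon\pi\to\Z/p$ be the character of $y^p-y=f$. If $\deg f$ is prime to $p$, let $\Pi_f$ be the quotient of $\pi$ by the closed normal subgroup generated by $I\cap\ker\chi_f$. It is a pair, and a morphism $\Pi_f\to G$ is the same as a homomorphism $\rho\colon\pi\to G$ with $\rho|_I=\tau^{\chi_f}$.

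Since $\PP^1$ is simply connected, $\tau$ normally generates $\Pi_f$. The kernel of the unique morphism $\Pi_f\to P$ is the fundamental group of a smooth projective curve. So $\Pi_f$ is finitely generated and does not change when $K$ is enlarged.

Write $\Pi_h$ for $\Pi_f$ when $f=\sum_{j\le h,\ p\nmid j}a_jx^j$ with the $a_j$ algebraically independent over $\F_p$. This pair depends only on $p$ and $h$. Multiplying $f$ by elements of $\F_p^\times$ shows that its isomorphism class is unchanged when $\tau$ is replaced by a nontrivial power. Let $h(G)$ be the least $h\ge1$ such that the pair $G$ is a quotient of $\Pi_h$, or $\infty$ if there is none. If $G$ is finite and $\tau\ne1$, spreading out and specializing the $a_j$ to $\overline{\F}_p$ shows that $h(G,\tau)\le h(G)$.

\begin{lemma}\label{lower}
If $G$ is finite and $(G,\langle\tau\rangle)$ is realizable with conductor $h$, then $r(G)\le h$.
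\end{lemma}
\begin{proof}
A Galois cover with inertia groups of order $p$ lifts to characteristic zero (\cite{SOS}, \cite{BM}). By the Riemann-Hurwitz formula the lift has $h+1$ branch points, and its inertia groups are conjugate to $\langle\tau\rangle$. Suitable inertia groups above $h$ of these points generate $G$.
\end{proof}

\section{Patching}\label{sec_patch}
We need a form of Raynaud's patching theorem which controls the conductor and allows tame inertia to cancel.

\begin{lemma}\label{patch}
Let $G$ be a finite pair, let $c\in C_G(\tau)$ have order $m$ prime to $p$, and let $\kappa\colon I\to\Z/m$ be the Kummer character of $x$. For $1\le i\le n$ let $\rho_i\colon\pi\to G$ satisfy
\[\rho_i|_I=\tau^{\chi_{f_i}}c^{e_i\kappa},\qquad \deg f_i\le h,\]
where $e_1=1$ and $\sum e_i\equiv0 \pmod m$. If $\tau$ and the images of the $\rho_i$ generate $G$, then $G$ is a quotient of $\Pi_{h'}$ for every $h'\ge n(h+1)-1$.
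\end{lemma}
\begin{proof}
Work over a completed algebraic closure $K'$ of $K((t))$. Choose distinct $a_i\in K$ and put $x_i=(x-a_i)/t$. Let $F$ be the polynomial of degree less than $n(h+1)$ with $F\equiv f_i(x_i)$ modulo $(x-a_i)^{h+1}$ for all $i$. Then $t^hF\in K[t][x]$. Choose $R>1$ in $|K'|$ with $|t|R^{h+1}<1$. The discs $D_i=\{|x_i|\le R\}$ are disjoint, and on $D_i$ we have
\[|F-f_i(x_i)|\le|t|R^{h+1}<1.\]
Hence $F$ and $f_i(x_i)$ define the same Artin-Schreier torsor on $D_i$. This remains true if we use $u^p\sim u$ to remove the exponents divisible by $p$ from $F$, and then add a sufficiently small polynomial. So we may assume that $\Pi_F=\Pi_{h'}$.

On $\mathcal U=\{|x_i|\ge R\text{ for all }i\}\subset\PP^1$ consider the $P\times\Z/m$-cover
\[y^p-y=F,\qquad w^m=\textstyle\prod_i(x-a_i)^{e_i}.\]
It is connected because $e_1=1$. It is branched only at $\infty$, where the second equation is unramified. On $|x_i|>1$, the constant torsor given by $\rho_i$ in the coordinate $x_i$ is induced from $\rho_i|_I$. So on the circle $|x_i|=R$ it agrees with the $G$-torsor induced from the cover of $\mathcal U$.

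Glue the torsors along these circles by isomorphisms of $\langle\tau,c\rangle$-torsors. By rigid GAGA we obtain a $G$-cover of $\PP^1_{K'}$ which is \'etale over $\A^1$ and has local monodromy $\tau^{\chi_F}$ at $\infty$. The stabilizer of the component through the distinguished sheet over $\mathcal U$ contains $\tau$, $c$ and the image of each $\rho_i$. So the cover is connected.
\end{proof}

The case $n=1$, $c=1$ shows that $h(G)=h(G,\tau)$ for finite $G$ with $\tau\neq1$, and that $G$ is a quotient of $\Pi_h$ for all $h\ge h(G)$. Since $\Pi_h$ is finitely generated, compactness shows that for a profinite pair $h(G)$ is the supremum over its finite quotients. Finally, if a finite pair $G$ is generated by subpairs $G_1,\dots,G_n$, then
\begin{equation}\label{sum}
h(G)\le n\big(1+\max_i h(G_i)\big).
\end{equation}

\section{Lifting covers}\label{sec_lift}
Let $A$ be an abelian normal subgroup of a finite pair $E$, and let $\Pi_f\to E/A$ be a morphism. The obstruction to lifting it to $E$ lies in the relative cohomology group $H^2(\pi,I;A)=H^2_c(\A^1,A)$. If it vanishes, the lifts form a torsor under the group of cocycles vanishing on $I$, which is $H^1_c(\A^1,A)$. We abbreviate these groups to $H^i_c(A)$.

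If $A$ is a $p$-group then $H^2_c(A)=0$, since a proper curve has $p$-cohomological dimension at most $1$. If $p\nmid|A|$ then $H^2_c(A)$ is isomorphic to the group of coinvariants $A_\pi$. For a nontrivial irreducible $\F_\ell[\Pi_f]$-module $V$, the Grothendieck-Ogg-Shafarevich formula gives
\begin{equation}\label{GOS}
\dim H^1_c(V)=\deg f\cdot\dim[V,\tau]-\dim V .
\end{equation}

\begin{lemma}\label{kummer}
Let $B$ be the image of a morphism $\Pi_h\to E/A$. Then some subpair $B'$ of $E$ with $h(B')\le|A|h$ maps onto $B$.
\end{lemma}
\begin{proof}
Pull back along $x\mapsto x^e$, where $e$ is the prime-to-$p$ part of $|A|$. The image remains $B$, which is quasi $p$. The obstruction is multiplied by $e$, so it vanishes. The new local character is $\chi_{f(x^e)}$, and Lemma \ref{patch} applies.
\end{proof}

The next result lifts through arbitrarily many layers without changing $f$.

\begin{proposition}\label{lift}
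Let $E$ be a finite pair with $r(E)\le s$. Let $N$ be a solvable normal subgroup such that $N/[N,E]$ is a $p$-group and every maximal subpair not containing $N$ has index prime to $p$. If $\deg f\ge2s(s+2)$, then every surjection $\Pi_f\to E/N$ lifts to a surjection $\Pi_f\to E$.
\end{proposition}
\begin{proof}
The hypotheses pass to quotients. By induction it suffices to find a normal subgroup $1\ne A\le N$ such that surjections onto $E/A$ lift to surjections onto $E$.

If $O_p(N)\ne1$, let $A$ be a minimal normal subgroup of $E$ inside it. A lift exists. It is onto, since otherwise its image would be a maximal subpair of $p$-power index not containing $N$.

Suppose $O_p(N)=1$. Then $N$ is not in the hypercenter of $E$, by the hypothesis on $N/[N,E]$. So we can choose $A\le N$ minimal among the nontrivial normal subgroups with $A=[A,E]$. Every smaller normal subgroup of $E$ inside $A$, in particular $A'=[A,A]$, is hypercentral. Hence $A$ is nilpotent, and so it is an $\ell$-group. As $E$ is generated by $p$-elements, hypercentral $\ell$-subgroups are central.

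Put $Z=A\cap Z(E)$. Then $A'\le Z$, and $V=A/Z$ is a nontrivial irreducible module. Let $v=\dim V$. The group $A'$ is elementary abelian. Composing a nonzero character $\lambda\colon A'\to\F_\ell$ with the commutator gives a nondegenerate invariant form on $V$, so $|A'|\le|\mathrm{Hom}_E(V,V^*)|\le|V|$. The group $A/A'$ is the sum of $s$ conjugates of $[A/A',\tau]$, so $|Z/A'|\le|V|^{s-1}$.

Since $A/A'$ has no coinvariants, the set $\Psi$ of lifts to $E/A'$ is a torsor under $H^1_c(A/A')$. The image $W$ of this group in $H^1_c(V)$ has codimension at most $(s-1)v$, because the cokernel embeds in $H^2_c(Z/A')$. By \eqref{GOS},
\[\dim H^1_c(V)\ge(2s+3)v,\qquad \dim W\ge(s+4)v.\]

For $\psi\in\Psi$ let $o(\psi)\in H^2_c(A')\cong A'$ be the obstruction to lifting to $E$. Let $a$ be a cocycle with values in $A/A'$, and let $\tilde a$ be a lift to $A$, both trivial on $I$. Then $o(a\psi)-o(\psi)$ is the class of $(g,g')\mapsto\tilde a_g\,{}^g\tilde a_{g'}\,\tilde a_{gg'}^{-1}$. Substituting $\tilde a\tilde b$ for $\tilde a$ shows that $o$ is a quadratic map, whose polarization is the cup product on $W$ defined by the commutator.

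Fix $\lambda\ne0$. By Poincar\'e duality, the radical of the corresponding cup product on $H^1_c(V)$ is the kernel of $H^1_c(V)\to H^1(\A^1,V)$. This is a quotient of $V^I$. So the rank on $W$ is at least $(2s+3)v-v-2(s-1)v=4v$. By the usual estimate for quadratic Gauss sums, the mean of $\exp(2\pi i\lambda(o(\psi))/\ell)$ over $\Psi$ has absolute value at most $|V|^{-2}$. Summing over $\lambda$, the proportion of $\psi$ with $o(\psi)=0$ is at least $|V|^{-1}-|V|^{-2}\ge|V|^{-2}$.

A non-surjective lift to $E/Z$ is determined by a complement of $V$, and there are at most $|V|^s$ complements. So the proportion of $\psi$ which are not onto $E/Z$ is at most $|V|^s/|W|\le|V|^{-4}$. Thus some lift to $E$ is onto $E/Z$. Its image is normal and contains $\tau$, so it is $E$.
\end{proof}

Let $\mathcal L$ be the class of finite solvable pairs $L$ with $r(L)\le2$ whose maximal subpairs all have index prime to $p$. Taking $E=N=L$ gives
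\begin{equation}\label{sixteen}
h(L)\le16\quad\text{for all }L\in\mathcal L.
\end{equation}

A pair $\Gamma$ is \emph{projective} if morphisms from $\Gamma$ lift through every surjection of finite pairs. For a finite $\F_p[\Gamma]$-module $A$, let $Z^1(\Gamma,\tau;A)$ be the space of cocycles vanishing at $\tau$. Let $\nu_\Gamma(A)$ be the sum of the dimensions of the nontrivial composition factors of $A$.

\begin{proposition}\label{proj}
Let $B$ be a finite pair with $r(B)\le r$. There is a projective pair $\Gamma$ mapping onto $B$ with $r(\Gamma)\le r$ and $h(\Gamma)\le h(B^*)+2r(r+2)$. For every finite $\F_p[\Gamma]$-module $A$ one has $\dim Z^1(\Gamma,\tau;A)\ge\nu_\Gamma(A)/p$.
\end{proposition}
\begin{proof}
Let $F$ be the free profinite product of $P$ with a free profinite group of rank $r$. It is a projective pair which maps onto $B^*$. Let $\Gamma$ be minimal among its subpairs mapping onto $B^*$. Then $r(\Gamma)\le r$. There is a morphism $F\to\Gamma$ over $B^*$. Its restriction to $\Gamma$ is onto by minimality, hence bijective since $\Gamma$ is finitely generated. So $\Gamma$ is a retract of $F$ and is projective.

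Let $E$ be a finite quotient of $\Gamma$ lying over $B^*$, with kernel $N$. Then $E\to B^*$ is minimal. So $N$ is solvable and lies in every maximal subpair. Moreover $N/[N,E]$ is a $p$-group, because a central extension of $B^*$ by $\Z/\ell$ splits with a complement containing $\tau$. Proposition \ref{lift} now bounds $h(E)$, and hence $h(\Gamma)$.

Projectivity, applied to semidirect products, shows that $Z^1(\Gamma,\tau;-)$ is exact. If $U$ is nontrivial and irreducible, the coboundaries of the vectors fixed by $\tau$ form a space of dimension $\dim U^\tau\ge\dim U/p$. The last assertion follows.
\end{proof}

\section{Groups with cyclic Sylow subgroups}\label{sec_cyclic}

\begin{proposition}\label{cyclic}
Let $G$ be a finite quasi $p$-group with cyclic Sylow $p$-subgroups. Let $\tau\in G$ have order $p$, and let $M$ be a proper subgroup containing $N_G(\langle\tau\rangle)$. Then over $\overline{\F}_p$ there is a homomorphism $\rho\colon\pi\to G$ with image not in $M$ and with $\rho|_I=\tau^{\chi_f}c^{\kappa}$, where $\deg f\le3p^2$ and $c$ is a $p'$-element commuting with $\tau$.
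\end{proposition}
\begin{proof}
Let $G_1$ be minimal among the quasi $p$-subgroups which contain $\tau$ and do not lie in $M$. For $g\in G_1\setminus M$, Sylow's theorem in $M$ shows that $\tau'=\tau^g\notin M$. So $G_1=\langle\tau,\tau'\rangle$. Take a $G_1$-cover $Y\to\PP^1$ over $\overline{\mathbb Q}_p$ with branch cycles $(\tau,\tau^{-1},\tau',\tau'^{-1})$ at four points which are distinct modulo $p$.

We use the following properties of its stable reduction (\cite[Propositions 2.4.8 and 2.4.11]{R99}, \cite[Section 2.3]{Ob}). The generic inertia groups of two adjacent components generate a $p$-group. The branch points specialize to components with nontrivial generic inertia. The components of the base with trivial generic inertia are tails of the tree, and the cover is \'etale over them away from the node.

Remove these tails and take a connected component of the preimage of what remains. All its generic inertia groups contain the same subgroup of order $p$, which we may take to be $\langle\tau\rangle$. So its stabilizer lies in $M$. The group $G_1$ is generated by this stabilizer and the stabilizers of the adjacent components over the removed tails. The latter are quasi $p$-groups containing $\tau$. By minimality one of them is $G_1$. We obtain a $G_1$-cover $Z\to\PP^1$, \'etale over $\A^1$, with $g(Z)\le g(Y)$.

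Its inertia group is $Q\rtimes C$, with $Q$ a cyclic $p$-group containing $\tau$ and $p\nmid|C|$. Let $|Q|=p^a$, and let $u_1<\dots<u_a$ be the positive upper jumps. The different exponent is at least $|QC|(1-1/p)(1+u_a)$. Comparing the Riemann-Hurwitz formulas for $Z$ and $Y$ gives $u_a\le3$. A Kummer pullback of degree $p-1$ makes the inertia group abelian, so $(p-1)u_1$ is an integer. Also $u_{i+1}\ge pu_i$. Hence $a\le2$.

Suppose $a=2$, so that $u_1<1$. The fixed field of $\langle\tau\rangle C$ in the local extension has degree $p$. Write it as $\overline{\F}_p((1/z))$ with $x=z^p+\cdots$. Its different exponent is $(p-1)(1+u_1)$, so $dx/dz$ has degree $(p-1)(1-u_1)>0$ in $z$. Let $F(z)$ be the polynomial part of $x$. All Hasse derivatives of $F$ of positive order have degree at most $\deg F'$. Therefore Hensel's Lemma solves $F(z+\eta)=x$ with $\eta\in z^{-1}\overline{\F}_p[[1/z]]$.

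It follows that the pullback of $Z$ along the polynomial map $F$ has inertia group $\langle\tau\rangle C$ and upper jump at most $3p$. It is connected. Otherwise $F$, which has prime degree, would be a subcover of $Z$, and $G_1$ would act transitively on $p$ points with $\tau$ acting trivially.

In both cases a Kummer pullback of degree $p-1$ gives the required $\rho$.
\end{proof}

\section{Simple groups and their products}\label{sec_simple}
A \emph{$\tau$-group} is a finite group $N$ with an automorphism $\tau$ such that $\tau^p=1$. Let $X_h(N)$ be the set of elements of $N$ which lie in the image of some morphism $\Pi_h\to N\rtimes P$. Call $N$ \emph{$h$-accessible} if $N=C_N(\tau)X_h(N)$. In that case every $\tau^n$ with $n\in N$ lies in such an image. The set $X_h(N)$ is symmetric and is normalized by $C_N(\tau)$. So \eqref{sum} gives
\begin{equation}\label{product}
\big(C_N(\tau)X_h(N)\big)^b\subseteq C_N(\tau)X_{b(h+1)}(N).
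\end{equation}
If $N$ is a pair, then $N\rtimes P\cong N\times P$, and the image of any morphism $\Pi_h\to N$ lies in $\langle\tau\rangle X_h(N)$.

\begin{lemma}\label{coprime}
A solvable $\tau$-group $N$ of order prime to $p$ is $16$-accessible.
\end{lemma}
\begin{proof}
Let $n\in N$ and $L=\langle\tau,\tau^n\rangle$. By Sylow's theorem $\tau^n=\tau^x$ for some $x\in L\cap N$. So $L\in\mathcal L$ and $n\in C_N(\tau)x$. Apply \eqref{sixteen}.
\end{proof}

The \emph{size} of a quasi-simple group with simple quotient $T$ will mean the rank of $T$ if $T$ is of Lie type, and $|T|$ otherwise. If $N$ is a quasi-simple $\tau$-group of bounded size with $\tau\ne1$, then $|Z(N)|$ is bounded. Moreover $|T:C_T(\tau)|$ and the order of the image of $C_N(\tau)$ in $T$ are at least $|T|^\delta$, with $\delta>0$ depending only on $p$ and the size. We also recall that $S^{3m}=N$ whenever $S\ni1$ is a symmetric generating set with $|S|\ge|N|/m$.

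\begin{proposition}\label{bounded}
For quasi-simple $\tau$-groups $N$ of bounded size with $\tau\ne1$, the number $h(N\rtimes P)$ is bounded.
\end{proposition}
\begin{proof}
Let $T=N/Z(N)$. It is enough to show that
\[X:=\langle C_T(\tau),X_h(T)\rangle\]
equals $T$ for a bounded $h$. Indeed, $\langle X_h(T)\rangle$ is then normal and nontrivial, so it is $T$. By Lemma \ref{kummer}, $X_{h'}(N)$ generates $N$ for a bounded $h'$. By Theorem \ref{quoted}(2), a bounded power of $C_N(\tau)\cup X_{h'}(N)$ is $N$. So $N$ is $h''$-accessible with $h''$ bounded, by \eqref{product}. Now apply Theorem \ref{quoted}(1) to the conjugates of the commutators $[t,\tau]$, $t\in T$. As $T$ has two generators, $r(N\rtimes P)$ is bounded, and \eqref{sum} concludes.

We treat Alternating and sporadic groups first, and then use induction on the rank. Thus $X$ contains every $\tau$-invariant subgroup which is solvable of order prime to $p$, or is quasi-simple and already treated.

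\smallskip
\emph{Case 1: Alternating and sporadic groups.} Here $\tau$ is inner. If $p^2\nmid|T|$, then $h(T)$ is finite by Raynaud's theorem and Abhyankar's Lemma. This covers the sporadic groups, $A_p$ and $A_{p+1}$, and also $PSL_2(p)$.

Let $T=A_d$. Then $X$ contains the Alternating group on each $p$-cycle of $\tau$, and that on each $p$-cycle together with a fixed point. For points $\omega,\omega'$ in different $p$-cycles, the even products of the transpositions $(\omega\tau^i,\omega'\tau^i)$ form a $\tau$-invariant $2$-group. All these subgroups together generate $A_d$.

\smallskip
\emph{Case 2: Lie type in characteristic $p$.} Suppose first that $\tau$ is a field automorphism. Then $X$ contains the standard Cartan subgroup, which acts irreducibly on the Frattini quotient of each root subgroup $U_{\pm\alpha}$ with $\alpha$ simple. As $C_T(\tau)$ meets $U_{\pm\alpha}$ outside its Frattini subgroup, $X=T$.

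Otherwise $\tau$ is a unipotent element of $T$. Suppose that $T=PSL_2(q)$, or that $T=PSU_3(q)$ and $\tau$ is a transvection. Then $\tau$ centralizes a Sylow $p$-subgroup and lies in a copy of $SL_2(p)$ or $PSL_2(p)$, and these two subgroups generate $T$. A regular unipotent element of $PSU_3(q)$ lies in an irreducible subgroup $\Omega_3(q)\cong PSL_2(q)$ and centralizes a group of transvections of order $q$. These generate $T$ by Mitchell's list of subgroups \cite{Mi}.

Now let the relative rank be at least $2$. Let $\Bor$ be a Borel subgroup containing $\tau$, with unipotent radical $U$ and set of simple roots $\Delta$. Call $\Bor$ \emph{active} if $\tau$ acts nontrivially on the $\alpha$-panel of $\Bor$ in the building for some $\alpha\in\Delta$. In that case choose an end node $\delta\ne\alpha$ of the diagram and put $E=O^{p'}(\Par_{\Delta\setminus\delta})$. We claim that $E\le X$.

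The group $L=E/O_p(E)$ is quasi-simple of smaller rank, and $\tau$ is nontrivial in it. The group $E$ is perfect: it is generated by $U_\delta$ and the root subgroups of the Levi factor, and $U_\delta$ is generated by its commutators with a torus of the latter. By induction $h(L^*)$ and $r(L)$ are bounded. So Proposition \ref{proj} gives $\Gamma\to L$ with $h(\Gamma)$ bounded. Suppose that the images of all its lifts to $E$ lie in a maximal subgroup $D$. Then $A=O_p(E)/(D\cap O_p(E))$ is a chief factor complemented by $D$, and it is nontrivial as a module since $E$ is perfect. Hence $Z^1(\Gamma,\tau;A)\ne0$. Twisting by a nonzero cocycle and lifting to $E$ gives an image outside $D$. This proves the claim.

So $X$ contains $U$ and $U_{-\alpha}$ whenever $\Bor$ is active at $\alpha$. Start from any chamber fixed by $\tau$ and follow a minimal gallery to an opposite chamber. The opposite chamber is not fixed, so the initial segment of fixed chambers ends at an active one. In particular an active $\Bor$ exists.

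If $X\ne T$, then Tits' lemma gives $X\le\Par_{\Delta\setminus\beta}$ for some $\beta$. Since $U_{-\beta}\not\le X$, the element $\tau$ fixes the $\beta$-panel of $\Bor$ pointwise. Take a gallery as above whose first step has type $\beta$. It leads to an active Borel subgroup not contained in $\Par_{\Delta\setminus\beta}$. Its unipotent radical lies in $X$, which is a contradiction.

\smallskip
\emph{Case 3: Lie type in characteristic $\ell$.} If $\tau$ normalizes a proper parabolic subgroup, it also normalizes an opposite one, since the number of opposites is a power of $\ell$. The two unipotent radicals lie in $X$ and generate $T$.

Assume that $\tau$ normalizes no proper parabolic subgroup. Then it is inner-diagonal, and by the Borel-Tits theorem it centralizes no nontrivial $\ell$-element. So it is a regular semisimple element of order $p$ in the adjoint group. This forces
\begin{equation}\label{coxeter}
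\text{the Coxeter number of }T\text{ is at most }p.
\end{equation}

(a) Suppose $T=PSL_p^\varepsilon(q)$ with $p\mid q-\varepsilon$, where $\varepsilon=-1$ denotes the unitary group. A lift $g\in GL^\varepsilon_p(q)$ of $\tau$ has characteristic polynomial $t^p-a$ with $a\in\mu_{q-\varepsilon}$. If $a$ is a $p$-th power in this group, then $g$ is diagonal in some basis, which is orthogonal in the unitary case. The subgroups $SL^\varepsilon_{p-1}(q)$ on the coordinate hyperplanes are $\tau$-invariant and generate $T$.

Otherwise $g$ is irreducible, so $C_T(\tau)$ contains a Singer subgroup. Also $g$ is conjugate to a monomial matrix lying over a $p$-cycle. Apply Proposition \ref{proj} to $A_p$ and lift to the projective monomial group. This shows that $X$ is not solvable, so $X=T$ by Theorem \ref{quoted}(7).

In the remaining cases let $G=\mathbf G^F$ be the simply connected form of $T$. By \eqref{coxeter}, either $p$ does not divide the order of the Weyl group, or $T=PSL_p^\varepsilon(q)$ with $p\nmid q-\varepsilon$. So $p\nmid|Z(G)|$ and the Sylow $p$-subgroups of $G$ are abelian. We regard $\tau$ as an element of $G$. Its centralizer in $\mathbf G$ is a maximal torus $\mathbf T$, and $\mathbf T^F$ contains a Sylow $p$-subgroup $S$ of $G$.

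(b) Suppose $S$ is not cyclic. For $1\ne x\in S$, the centralizer $C_{\mathbf G}(x)$ is a proper Levi subgroup, and $C_G(x)=\mathbf T^FK_x$ with $K_x=O^{\ell'}(C_G(x))$. The group $K_x$ is a central product of $\tau$-invariant groups of Lie type of smaller rank. Those which are not quasi-simple have no automorphism of order $p$. So $K=\langle K_x:1\ne x\in S\rangle$ maps into $X$. Any root is trivial on some $x\ne1$ in $S$, so $K$ is not central. Its normalizer contains $N_G(S)$ and all $C_G(x)$. By the Frattini argument it contains $N_G(Q)$ for all $1\ne Q\le S$. By Theorem \ref{quoted}(6), $K$ is normal. Hence $K=G$.

(c) Suppose $S$ is cyclic. Let $H$ be generated by the images of all morphisms $\Pi_h\to G$. It is normalized by $N_G(\langle\tau\rangle)$. If $H\ne G$, apply Proposition \ref{cyclic} with $M=N_G(H)$ to obtain $\rho$ and $c\in\mathbf T^F$. The order of $c$ may be large, so we cancel it by patching.

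On the cocharacters of $\mathbf T$ write $F=qw$, with $q$ a power of $\ell$ and $w$ of bounded order $e$. For Suzuki and Ree groups write $F^2=qw$ instead. The map $w$ fixes no cocharacter $\lambda\ne0$. Otherwise $\lambda$, or $F\lambda+\sqrt q\,\lambda$ in the Suzuki and Ree case, would define a proper $F$-stable parabolic subgroup containing $\tau$. So $\sum_{i<e}w^i=0$. Since $q$ acts on $\mathbf T^F$ as $w^{-1}$, we get
\[c^{1+q+\dots+q^{e-1}}=1 .\]
The standard field automorphism $t\mapsto t^\ell$ sends the semisimple element $\tau c$ to a $\mathbf G$-conjugate of $(\tau c)^\ell$. This is a $G$-conjugate, because $\mathbf G$ is simply connected. Thus $G$ has an automorphism $\alpha$ with $\alpha(\tau)=\tau^q$ and $\alpha(c)=c^q$. Apply Lemma \ref{patch} to the homomorphisms $\alpha^i\rho$ with $0\le i<e$. It shows that the image of $\rho$ lies in $H$ once $h\ge e(3p^2+1)$. This is a contradiction, so $H=G$ and $X=T$.
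\end{proof}

Call a $\tau$-group \emph{$n$-basic} if it is of one of three kinds: centralized by $\tau$; solvable of order prime to $p$; or a central product of any number of $\tau$-invariant quasi-simple groups of size at most $n$.

\begin{lemma}\label{basic}
Every $n$-basic group is $h$-accessible, with $h$ depending only on $p$ and $n$.
\end{lemma}
\begin{proof}
Only the third kind needs proof. Accessibility passes to quotients, and factors centralized by $\tau$ can be ignored. So let $N=\prod_iN_i^{m_i}$, where the $N_i$ are the universal covers of pairwise non-isomorphic simple $\tau$-groups with $\tau\ne1$.

By Proposition \ref{bounded} there are surjections $\Pi_h\to N_i\rtimes P$ for a bounded $h$. Their product is onto $(\prod_iN_i)\rtimes P$, since otherwise two of the simple quotients would be $\tau$-isomorphic. So $X_h(N)$ contains the diagonally embedded subgroup $D=\prod_iN_i$.

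By Theorem \ref{quoted}(3) and the remarks before Proposition \ref{bounded}, each $N_i$ is a product of a bounded number $b$ of conjugates of $C_{N_i}(\tau)$. Using the same conjugating elements in all $m_i$ coordinates gives $N=C_N(\tau)^{d_1}\cdots C_N(\tau)^{d_b}$ with $d_j\in D$. Apply \eqref{product}.
\end{proof}

\begin{proposition}\label{width}
There is an $n=n(p)$ with the following property. If a $\tau$-group $N$ is a product of non-abelian simple groups, then every element of $N$ is a product of $n$ elements which lie in $\tau$-invariant $n$-basic subgroups.
\end{proposition}
\begin{proof}
A direct product of $n$-basic groups of the same kind is $n$-basic. So it suffices to treat one $\tau$-orbit of simple factors. If $N=T^p$ with the factors permuted cyclically, an involution in a single factor lies in a $\tau$-invariant $2$-group, and Theorem \ref{quoted}(1) applies. If $N=T$ is simple, we may assume that its size is large. Then it is Alternating or classical.

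Let $T=A_d$. Every element is a product of two elements of $S_d$ of order at most $2$. The transpositions of such an element form a multigraph of degree at most $p$ on the set of $\tau$-orbits. Color its edges with $2p$ colors so that adjacent edges differ. Each color gives a permutation preserving the parts of a partition into $\tau$-invariant sets of size at most $2p$. Merge parts so that each has bounded size, at least five points and at least three $\tau$-orbits. On each part $\tau$ then commutes with an odd permutation, which swaps two orbits of equal length. So each color gives an element of $C_{S_d}(\tau)$ times an element of a product of bounded Alternating groups. Collecting the centralizing factors on the left proves the assertion.

Let $T$ be classical. We will find $\tau$-invariant opposite parabolic subgroups $LV$ and $LV^-$, with unipotent radicals $V$ and $V^-$, such that $|V|\ge|T|^{1/5}$ and the assertion holds for the elements of $V$ and $V^-$. This suffices. Indeed $T=LVV^-V$, so every conjugate of $V$ lies in $VV^-VV^-V$, and Theorem \ref{quoted}(1) applies to the union of these conjugates. In large dimension, the bound on $|V|$ holds for the stabilizer of a subspace $W$ of the natural module whose dimension is within a bounded distance of half the total. Here $W$ is required to be totally singular if there is a form.

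In characteristic $\ell$ the radicals are basic, and an invariant opposite exists as before. A field automorphism normalizes a Borel subgroup. Otherwise, in the linear case the natural module is a sum of $\tau$-invariant subspaces of dimension at most $p$, which gives $W$. If there is a form, let $W$ be a maximal invariant totally singular subspace. Then $\dim W^\perp/W$ is bounded by \eqref{coxeter}.

In characteristic $p$ the natural module is $\bigoplus_{j\le p}S_j\otimes M_j$, with $\tau$ acting only on the $S_j$. For unipotent $\tau$, the space $S_j$ is a Jordan block of size $j$. For a field automorphism there is one summand, in which $S_j$ is the field of definition regarded as a space over the fixed field. If there is a form, the sum is orthogonal and the form is a tensor product on each summand (\cite[IV.2]{SS}).

Halve each $M_j$ in the linear case, and take its Witt decomposition otherwise. This gives an invariant decomposition $W\oplus W'\oplus W_0$ with $\dim W_0$ bounded, where $W_0=0$ in the linear case. Use the stabilizers of $W$ and $W'$.

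Call $v\in V$ \emph{small} if it preserves the summands of a decomposition of the natural module into $\tau$-invariant subspaces of bounded dimension, orthogonal if there is a form. After merging summands so that each has dimension at least $7$, we see that a small element lies in a basic subgroup of the third kind. It remains to write each $v\in V$ as a bounded product of small elements.

The component of $v$ in $\mathrm{Hom}(W_0,W)$ has image in an invariant direct summand of $W$ of bounded dimension. So it is also the component of a small element. What remains lies in an abelian subgroup of $\mathrm{Hom}(W',W)$. It is a sum of boundedly many tensors $a\otimes y$, symmetrized as the form requires. Here $a$ involves only the $S_j$, and $y$ is a matrix between two multiplicity spaces of $W$ and $W'$. If the bases of these two spaces can be chosen independently, $y$ can be diagonalized. If the form makes them dual, $y$ is a sum of two symmetric, alternating or (skew-)Hermitian matrices. Each of these can be made block diagonal with blocks of size at most $2$. The corresponding elements are small. The same argument applies to $V^-$.
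\end{proof}

\begin{theorem}\label{semisimple}
There is an $h_0=h_0(p)$ with the following property. Let $N$ be a $\tau$-group such that $Z(N)$ has order prime to $p$ and $N/Z(N)$ is a product of non-abelian simple groups. Then $N$ is $h_0$-accessible.
\end{theorem}
\begin{proof}
The preimage of an $n$-basic subgroup of $N/Z(N)$ is the product of $Z(N)$ and an $n$-basic subgroup. Now combine Proposition \ref{width}, Lemma \ref{basic} and \eqref{product}.
\end{proof}

\begin{corollary}\label{sharp}
If a finite pair $G$ is a product of non-abelian simple groups, then $r(G)\le h(G)\le(h_0+1)r(G)$. If $G$ is simple and $\tau\ne1$, then $h(G)$ equals $\log|G|/\log|\tau^G|$ up to a bounded factor.
\end{corollary}
\begin{proof}
The first assertion follows from Lemma \ref{lower}, Theorem \ref{semisimple} and \eqref{sum}. A simple group acts freely by conjugation on its generating tuples, so $|G|\le|\tau^G|^{r(G)}$. The matching upper bound for $r(G)$ follows from Theorem \ref{quoted}(1), as $G$ has two generators.
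\end{proof}

\section{Arbitrary finite and profinite groups}\label{sec_general}
Fix $r$, and let $G$ be a finite pair with $r(G)\le r$. For a group $M$, let $M^\circ$ be the verbal subgroup defined by the laws of the Symmetric group $S_{2p^2}$. It acts trivially on every $M$-orbit of size at most $2p^2$. The variety generated by a finite group is locally finite. So $G^\circ$ has bounded index and boundedly many generators. Put
\[J=(G^\circ)_0\cap[G^\circ,G^\circ].\]
Then $G/J$ has a normal series of bounded length whose factors are abelian or are products of non-abelian simple groups.

\begin{lemma}\label{support}
There is an $\epsilon=\epsilon(p,r)\in(0,1]$ such that the following hold for every subpair $M$ with $r(M)\le r$ and $MJ=G$.
\begin{enumerate}
\item If $A$ is a nontrivial irreducible $\F_p[G]$-module, then $\nu_M(A)\ge\epsilon\dim A$.
\item If $\Omega$ is a transitive $G$-set with $|\Omega|>2p$, then at least $\epsilon|\Omega|$ points are moved by $\tau$ and lie in $M$-orbits of size greater than $2p$.
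\end{enumerate}
\end{lemma}
\begin{proof}
Both assertions are clear if $G^\circ$ acts trivially, since $MG^\circ=G$. Otherwise $G^\circ$ fixes no nonzero vector, respectively no point. Verbal subgroups are preserved by surjections, so $M^\circ J=G^\circ$. By Theorem \ref{quoted}(5), $G^\circ$ is generated by a bounded number $b$ of conjugates of elements of $M^\circ$.

In (2), some element of $M^\circ$ therefore moves at least $|\Omega|/b$ points. These lie in $M$-orbits of size greater than $2p$, and $\tau$ moves at least $1/r$ of each such orbit.

In (1), put $K=O^p(M)$. It has index at most $p$. So it contains $M^\circ$, has at most $pr$ generators, and satisfies $\nu_K(A)=\nu_M(A)$. As above, $\dim A/A^K\ge\dim A/b$. The function $\dim H^1(K,-)-\dim H^0(K,-)$ is subadditive in short exact sequences. It equals $-1$ on the trivial module and is at most $pr\dim U$ on any module $U$. Hence
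\[-\dim A^K\le pr\,\nu_K(A)-\big(\dim A-\nu_K(A)\big).\]
This gives $(pr+1)\nu_M(A)\ge\dim A/b$.
\end{proof}

\begin{lemma}\label{nonabelian}
There is an $m_0=m_0(p,r)$ with the following property. Let $H$ be a quotient of $G$, and let $A$ be a non-abelian minimal normal subgroup of $H$ inside the image of $J$. Let $M_1,\dots,M_m\le H$, with $m\ge m_0$, be images of subpairs as in Lemma \ref{support}. Then there are $c_i\in C_A(\tau)$ such that no maximal subgroup $D$ with $DA=H$ contains all the $M_i^{c_i}$.
\end{lemma}
\begin{proof}
Write $A=\prod_{\omega\in\Omega}T_\omega$ with $T_\omega\cong T$ simple. The group $G^\circ$ acts nontrivially on $\Omega$. Otherwise the $T_\omega$ would be simple chief factors of $G^\circ$, and $J$ would centralize $A$. In particular $|\Omega|>2p^2$.

Each $p$-cycle $\gamma$ of $\tau$ on $\Omega$ gives a diagonal subgroup $C_\gamma\cong T$ centralized by $\tau$. Choose the $c_i$ independently and uniformly in $C=\prod_\gamma C_\gamma$.

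Fix a maximal subgroup $D$ with $DA=H$, and let $M$ be one of the $M_i$. There are three possibilities.
\begin{enumerate}
\item[(i)] $D\cap A=1$.
\item[(ii)] $D\cap A$ is a product of full diagonal subgroups over the blocks of an $H$-invariant partition of $\Omega$, with blocks of size at least $2$.
\item[(iii)] $D\cap A=\prod_\omega R_\omega$, where the $R_\omega<T_\omega$ are nontrivial and conjugate under $D$.
\end{enumerate}
In (i) and (ii) put $R_\omega=1$. In (i) and (iii) regard $\Omega$ as a single block. In all cases $|H:D|\le t^{|\Omega|}$, where $t=|T_\omega:R_\omega|$.

Call a $p$-cycle \emph{good} if it lies in an $M$-orbit of size greater than $2p$ and contains no block. There are at least $\epsilon|\Omega|/p$ good cycles. Indeed, a block inside a cycle must equal that cycle. If the blocks do not have size $p$, apply Lemma \ref{support}(2) to $\Omega$. If they do, apply it to the set of blocks.

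For each good $\gamma$ choose $\omega\in\gamma$, and $\omega'\notin\gamma$ in the block of $\omega$. A random $x\in M$ sends either point into $\gamma$ with probability less than $1/2$. So we can choose $x\in M$ with $\omega x,\omega'x\notin\gamma$. Join $\gamma$ to the cycles containing $\omega'$, $\omega x$ and $\omega'x$. This directed graph has out-degree at most $3$, so it is $7$-colorable. Hence there is a set $\Sigma$ of at least $\epsilon|\Omega|/7p$ good cycles, no two of which are joined.

Suppose that $M^c$ and $M^{cd}$ both lie in $D$, where $c\in C$ and $d\in\prod_{\gamma\in\Sigma}C_\gamma$. For $\gamma\in\Sigma$ take the data chosen above and put $z=x^c$. The element $z^dz^{-1}=d^{-1}(zdz^{-1})$ lies in $D\cap A$. Its coordinate at $\omega$ is $d_\omega^{-1}$, and its coordinate at $\omega'$ is $1$. In each of the three cases this forces $d_\omega\in R_\omega$. Therefore
\[\mathrm{Prob}(M^c\le D)\le t^{-|\Sigma|}\le|H:D|^{-\epsilon/7p}.\]

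Finally we count the subgroups $D$ of index $n$. If $D$ contains $C_H(A)$, it is core-free in $H/C_H(A)$. By Theorem \ref{quoted}(4) there are $O(n^{3/2})$ of these. Otherwise $D\cap A$ is normal in $DC_H(A)=H$, so $D$ is a complement of $A$. There are at most $|A|^r=n^r$ of these. The probability that some $D$ contains all the $M_i^{c_i}$ is thus at most
\[\sum_{n\ge2}\big(O(n^{3/2})+n^r\big)\,n^{-m\epsilon/7p}.\]
This is less than $1$ once $m$ exceeds a bounded number.
\end{proof}

\begin{proposition}\label{extension}
Let $N$ be a normal subgroup of $G$. Assume that $N$ is as in Theorem \ref{semisimple}, or is nilpotent, or equals $J$. Then $h(G)$ is bounded in terms of $p$, $r$ and $h((G/N)^*)$.
\end{proposition}
\begin{proof}
Let $\Gamma\to G/N$ be given by Proposition \ref{proj}. The image $M$ of any lift $\Gamma\to G$ satisfies $MN=G$, $r(M)\le r$ and $h(M)\le h(\Gamma)$.

In the first case, $G$ is generated by $M$ and $r$ elements $\tau^n$ with $n\in N$. So Theorem \ref{semisimple} and \eqref{sum} give the result.

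In the other two cases fix bounded integers $m>\max(m_0,pr/\epsilon)$ and $n>r^2$. Descend along a $G$-chief series of $N$. In each of the resulting quotients of $G$ we construct the following data, which together generate that quotient:
\begin{itemize}
\item the images of morphisms $\varphi_1,\dots,\varphi_m$ from $\Gamma$ which lift $\Gamma\to G/N$;
\item elements $\tau_1,\dots,\tau_n$ such that $L_j=\langle\tau,\tau_j\rangle$ belongs to $\mathcal L$ and $\tau_j$ is conjugate to $\tau$ in $L_j$.
\end{itemize}
In $G/N$ take every $\varphi_i$ to be the given surjection and every $\tau_j$ to be $\tau$.

Suppose the data have been found in $H/A$, where $A$ is minimal normal in $H$. Lift the $\varphi_i$ to $H$ by projectivity. Any such lift lifts further to $G$, so Lemma \ref{support} applies to its image when $N=J$. For each $j$ choose a subpair $L'_j$ of $H$ which is minimal over $L_j$. By Lemma \ref{frattini} it belongs to $\mathcal L$. It is generated by $\tau$ and an $L'_j$-conjugate $\tau'_j$ of $\tau$ lifting $\tau_j$. The lifted data generate a supplement of $A$, and we adjust them until they generate $H$.

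\emph{$A$ is central.} The supplement is normal and contains $\tau$, so it is $H$.

\emph{$A$ is not abelian.} Then $N=J$. Conjugate the $\varphi_i$ by the elements $c_i$ of Lemma \ref{nonabelian}.

In the remaining cases $A$ is abelian and not central. Data which fail to generate lie in a complement of $A$. There are at most $|A|^r$ complements, and each contains at most one lift of the data. So it suffices to find more than $|A|^r$ lifts.

\emph{$A$ is a $p$-group.} We have $\nu_\Gamma(A)\ge\epsilon\dim A$ for the action through each $\varphi_i$. For $N=J$ this is Lemma \ref{support}(1). A nilpotent $N$ centralizes $A$, so that $\Gamma$ acts irreducibly. By Proposition \ref{proj}, the $\varphi_i$ together have at least $|A|^{m\epsilon/p}>|A|^r$ lifts.

\emph{$A$ is an $\ell$-group.} Replace $\tau'_j$ by any $A$-conjugate $\tau''_j$. The group $L''_j=\langle\tau,\tau''_j\rangle$ is an extension of $L_j$ by an $\ell$-group. By Sylow's theorem $\tau''_j$ is conjugate to $\tau$ in $L''_j$. A maximal subpair of $L''_j$ either comes from $L_j$ or has $\ell$-power index. So $L''_j\in\mathcal L$. The number of choices is $|[A,\tau]|^n\ge|A|^{n/r}>|A|^r$.

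At the end $G$ is generated by $m$ quotients of $\Gamma$ and $n$ members of $\mathcal L$. By \eqref{sum} and \eqref{sixteen},
\[h(G)\le(m+n)\big(1+\max(h(\Gamma),16)\big).\qedhere\]
\end{proof}

\begin{theorem}\label{main}
There is a number $H(p,r)$ such that $h(G)\le H(p,r)$ for every finite pair $G$ with $r(G)\le r$.
\end{theorem}
\begin{proof}
Choose a chain of surjections $G/J=B_t\to\dots\to B_0=1$ of bounded length, whose kernels are abelian or are products of non-abelian simple groups. The kernel of $B_{i+1}^*\to B_i$ is nilpotent or is as in Theorem \ref{semisimple}, and $r(B_{i+1}^*)\le r$. So Proposition \ref{extension} bounds $h(B_{i+1}^*)$ in terms of $h(B_i^*)$. Thus $h((G/J)^*)$ is bounded. Apply Proposition \ref{extension} once more with $N=J$.
\end{proof}

Since $h(G)=h(G,\tau)$, this proves Theorem \ref{A}.

\begin{corollary}\label{profinite}
Let $k$ have infinite transcendence degree over $\F_p$, and let $G$ be a profinite pair with $\tau\ne1$. Then $G$ is a quotient of $\pi_1(\A^1_k)$ with inertia group $\langle\tau\rangle$ if and only if $r(G)<\infty$.
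\end{corollary}
\begin{proof}
If $r(G)\le r$, then every finite quotient of $G$ is a quotient of $\Pi_{H(p,r)}$. By compactness so is $G$. The hypothesis on $k$ allows the defining polynomial of $\Pi_{H(p,r)}$ to be chosen in $k[x]$.

Conversely, suppose $G$ occurs, and let $h$ be the conductor of the local extension of degree $p$. By Lemma \ref{lower}, every finite quotient of $G$ is generated by $h$ conjugates of $\tau$. By compactness $r(G)\le h$.
\end{proof}

\begin{remark}
The restriction $p>13$ enters only through Sections \ref{sec_cyclic} and \ref{sec_simple}. For solvable and prosolvable groups these sections are not needed, and Theorem \ref{main} and Corollary \ref{profinite} hold for every odd $p$.
\end{remark}

\end{document}
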